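\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem*{theo*}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Local law and bulk universality for Brownian motion on $GL_N(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of the Brownian motions on $GL_N(\C)$ down to the scale of their spacing. We prove a local law with error $O(\log N)$, valid in the whole plane and for an arbitrary initial matrix. For the process started at the identity, we compute the joint law of the eigenvalues: it is a planar Coulomb gas driven by hidden angles, whose law is the same as for the unitary Brownian motion. We deduce that, at every time, the local statistics averaged over any compact part of the bulk converge to those of the Ginibre point process.
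\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Large-$N$ limits}
Let $N\ge2$, $\tr=\frac1N\Tr$, and $\zeta\in\C$ with $|\zeta|\le1$. Let $(W_t)_{t\ge0}$ be the centered Brownian motion on $M_N(\C)$ with covariations
$$dW_{jk}\,d\overline{W}_{j'k'}=\delta_{jj'}\delta_{kk'}\,dt/N,\qquad dW_{jk}\,dW_{j'k'}=\zeta\,\delta_{jk'}\delta_{kj'}\,dt/N,$$
and let $(G_t)_{t\ge0}$ be the solution of
$$dG_t=dW_t\,G_t+\tfrac\zeta2G_t\,dt,\qquad G_0=I_N.$$
The value $\zeta=0$ gives the standard Brownian motion on $GL_N(\C)$, and $\zeta=-1$ gives the Brownian motion on $U(N)$. The same equation, driven by a free elliptic Brownian motion, defines the free multiplicative Brownian motion $(g_t)_{t\ge0}$ in a $W^*$-probability space $(\mathcal A,\tau)$. The following theorem was conjectured by Biane~\cite{Biane}.

\begin{theo*}[C\'ebron~\cite{Cebron}]
Let $\zeta=0$. For all noncommutative polynomials $P_0,\ldots,P_n$ in a variable, its adjoint and their inverses,
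$$\E\big[\tr P_0(G_t)\cdots\tr P_n(G_t)\big]=\tau(P_0(g_t))\cdots\tau(P_n(g_t))+O(1/N^2).$$
\end{theo*}

The convergence was obtained independently by Kemp~\cite{Kemp}. Banna, Capitaine and C\'ebron~\cite{BCC} proved that, for every $\zeta$, it holds almost surely, strongly, and jointly with strongly convergent deterministic matrices. Since $G_t$ is not normal, these results do not determine the distribution of its eigenvalues. The candidate limit is the Brown measure of $g_t$, computed in~\cite{DHK,HH}, and it was confirmed recently.

\begin{theo*}[Brailovskaya, Cook, Kemp and Parraud~\cite{BCKP}]
Let $t>0$, and let $B\in GL_N(\C)$ converge in $*$-distribution as $N\to\infty$. Then the empirical eigenvalue distribution of $G_tB$ converges weakly, almost surely, to a deterministic measure.
\end{theo*}

To our knowledge, no rate is known in this theorem, and nothing is known about the eigenvalues on smaller scales. These are the questions treated here.

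\subsection*{Local law}
Let $B\in M_N(\C)$ and let $\lambda_1,\ldots,\lambda_N$ be the eigenvalues of $G_tB$. We take $g_t$ free from $(M_N(\C),\tr)$, denote by $\mu_{t,B}$ the Brown measure of $g_tB$, and set
$$h_N(\lambda)=\log|\det(G_tB-\lambda)|-N\int\log|\lambda'-\lambda|\,\mu_{t,B}(d\lambda').$$

\begin{theo}\label{local}
Let $T\ge1$. There exist $c,C>0$, depending only on $T$, such that the following holds for all $N\ge2$, $|\zeta|\le1$, $t\in[N^{-T},T]$ and $B\in M_N(\C)$.
\begin{enumerate}
\item For all $\lambda\ne0$, we have $\E[\exp(c|h_N(\lambda)|)]\le N^C$.
\item For all $f\in C^2_c(\C)$ and $a\ge0$, with probability at least $1-e^{-ca}$,
$$\Big|\sum_{j=1}^Nf(\lambda_j)-N\int f\,d\mu_{t,B}\Big|\le(C\log N+a)\,\|\Delta f\|_{L^1}.$$
\end{enumerate}
\end{theo}

For a fixed $f$, the rate of convergence is thus $\log N/N$. Since $\|\Delta f\|_{L^1}$ is invariant under dilations, the estimate is informative on every disc expected to contain many more than $\log N$ eigenvalues. There is no assumption on $B$, on the regularity of $\mu_{t,B}$, or on the distance to the edge. Theorem~\ref{univ} below shows that the error cannot be $o(1)\|\Delta f\|_{L^1}$, so the bound is optimal up to the logarithm.

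The proof, in Section~\ref{sec:local}, starts from a finite-$N$ version of the Hamilton--Jacobi equation of Driver, Hall and Kemp~\cite{DHK}. First-order equations were used to prove rigidity in~\cite{HL,AL}, by following their characteristics. We use instead a weighted exponential integral, which removes the need for a stability analysis. For the local circular law, see~\cite{BYY}.

\subsection*{Joint law of the eigenvalues}
From now on in this introduction, $B=I_N$. For $z\in\C^N$, set
$$\mathcal V(z)=\prod_{j<k}\Big|2\sinh\frac{z_j-z_k}2\Big|^2 .$$
Let $\xi_1,\ldots,\xi_N$ be independent centered complex Gaussian variables with $\E|\xi_j|^2=t/N$ and $\E\xi_j^2=\zeta t/N$. For $u\in\mathbb R^N$, let $P^\zeta_u$ be the law of $z=iu+\xi$, weighted by $\mathcal V(z)$ and normalized.

\begin{theo}\label{joint}
Let $t>0$. There exists a probability measure $\Pi$ on $[0,2\pi)^N$, which does not depend on $\zeta$, with the following property. For all $|\zeta|\le1$, if $u$ has law $\Pi$ and $z$ has conditional law $P_u^\zeta$, then $\{e^{z_1},\ldots,e^{z_N}\}$ is distributed as the spectrum of $G_t$.
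\end{theo}

The measure $\Pi$ is given in~\eqref{Pi}. It involves the horizontal Brownian motion over the flag manifold, a process studied in~\cite{BDKW}. Theorem~\ref{joint} is a finite-$N$ counterpart of two observations of~\cite{DHK,HH}: in logarithmic coordinates the density of the Brown measure is constant in one direction, and the Brown measures for different $\zeta$ are images of each other.

\subsection*{Bulk universality}
Let $\nu_t(\phi)\,d\phi$ be the distribution of the argument of the free unitary Brownian motion, and set
$$I_t=\{\phi:\nu_t(\phi)>0\},\qquad \psi(\phi)=\mathrm{p.v.}\int_0^{2\pi}\cot\frac{\phi-\theta}2\,\nu_t(\theta)\,d\theta,\qquad\omega=\omega_1+i\omega_2=t(1+\zeta).$$
We write $\mu_t=\mu_{t,I_N}$. The parameters $(s,\tau)$ of~\cite{HH} are our $(t,\omega)$, and the result of that paper reads as follows.

\begin{theo*}[Driver, Hall and Kemp~\cite{DHK}; Hall and Ho~\cite{HH}]
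Let $|\zeta|<1$ and $t>0$. The map
\begin{equation}\label{param}
(\phi,v)\mapsto\exp\big(i\phi-\omega(v+i\psi(\phi)/2)\big)
\end{equation}
is a diffeomorphism from $\{\phi\in I_t/2\pi\mathbb Z,\ |v|<\pi\nu_t(\phi)\}$ onto an open set $\Sigma_t$, and it sends $\frac1{2\pi}d\phi\,dv$ to $\mu_t$.
\end{theo*}

Let $\sigma(\lambda)$ be the density of $\mu_t$ on $\Sigma_t$. For $\sigma>0$, the Ginibre process $\mathrm{Gin}_\sigma$ is the determinantal process on $\C$ with kernel $\sigma\exp\big(\pi\sigma(z\bar w-|z|^2/2-|w|^2/2)\big)$. A measurable function $F$ of a point configuration is called \emph{local} if it depends only on the points in a fixed disc, and is bounded by a polynomial in their number.

\begin{theo}\label{univ}
Let $|\zeta|<1$ and $t>0$, and let $O$ be a Borel set with compact closure in $\Sigma_t$. For every local function $F$, as $N\to\infty$,
$$\int_OF\big(\{\sqrt N(\lambda_j-\lambda)\}_{1\le j\le N}\big)\,d^2\lambda\longrightarrow\int_O\E\big[F(\mathrm{Gin}_{\sigma(\lambda)})\big]\,d^2\lambda\qquad\text{in }L^1.$$
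\end{theo}

In particular, all correlation functions and gap probabilities, averaged over $O$, converge to their Ginibre values. The statement concerns the empirical field, in the language of~\cite{LS}, and holds for a single typical matrix. The set $O$ is arbitrary but fixed: we do not prove convergence at one prescribed point $\lambda$, nor at the edge.

For matrices with independent entries, bulk universality was proved by Maltsev and Osman~\cite{MO} using an additive Gaussian component. Our route is different. In Section~\ref{sec:det}, we show that $P_u^\zeta$ is close in entropy to a determinantal process, whose weight is built from a measure $\beta$ independent of $\zeta$. In Section~\ref{sec:unit}, we study $\beta$ by taking $\zeta=-1$, because the scale $N^{-1/2}$ is only mesoscopic for the unitary Brownian motion. Section~\ref{sec:univ} concludes with a reproducing kernel argument taken from~\cite{Berman,AHM}.

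\section{The local law}\label{sec:local}

The goal of this section is Theorem~\ref{local}. We first compare a regularized determinant with its free analogue, and then remove the regularization. Constants depend only on $T$.

\subsection{A stochastic Hamilton--Jacobi equation}
For $z\in\C/2\pi i\mathbb Z$ and $\eps>0$, set $A=e^{-z}G_tB$, $Y=A-1$, $R=(Y^*Y+\eps)^{-1}$, and
$$\Phi_N(z,\eps)=\tr\log(Y^*Y+\eps).$$
We define $\Phi(z,\eps)$ by the same formula with $g_t$ and $\tau$. Set also
$$p=\partial_\eps\Phi_N=\tr R,\qquad q=-\partial_z\Phi_N=\tr(ARY^*),\qquad w=\tr(ARA^*),\qquad v=w+(1+\eps)p.$$
From $A=Y+1$ and $\tr(YRY^*)=1-\eps p$, we get $w=2\Re q-1+(1+\eps)p$.

\begin{lemma}\label{hj}
We have
$$d\Phi_N=\big(\eps pw+\Re(\zeta q(1-q))\big)dt+dM,$$
where $M$ is a martingale with $d\langle M\rangle\le4w\,dt/N^2$. Moreover, $|q|^2\le w\le2+2/\eps$, we have $v\le6$ if $\eps\ge1$, and, for a universal constant $C$,
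\begin{equation}\label{dom}
1+|q|+|\partial_zq|+\eps|\partial_zp|+\eps|\partial_\eps v|\le Cv.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde R=(YY^*+\eps)^{-1}$ and $X=ARY^*$. To second order, an increment $dY$ changes $\Phi_N$ by
$$2\Re\tr(RY^*dY)+\eps\tr(R\,dY^*\tilde R\,dY)-\Re\tr(RY^*dY\,RY^*dY).$$
Here $dY=dW\,A+\frac\zeta2A\,dt$. The rules $dW^*Z\,dW=\tr(Z)\,dt$ and $dW\,Z\,dW=\zeta\tr(Z)\,dt$ give the equation, with $dM=2\Re\tr(X\,dW)$. Since $XX^*\le ARA^*$, we obtain the bound on $\langle M\rangle$, and $|q|^2\le w$.

The triangle inequality gives $w\le2\tr(YRY^*)+2p$ and $\tr(YRY^*)\le2w+2p$. The first inequality yields the upper bounds on $w$ and $v$, and the second yields $v\ge1/2$. Finally, $\partial_zq=-q+\tr(X^2)$ and $\eps\partial_zp=\tr(X\eps\tilde R)$, while $\eps R\le1$ implies $\eps|\partial_\eps v|\le v$. This proves~\eqref{dom}.
\end{proof}

\subsection{Comparison with the free process}

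\begin{proposition}\label{comp}
There is a universal constant $K\ge1$ such that, for all $t\le T$, all $z_0$ and all $\eps_0\le1$,
$$\E\big[\exp(N|\Phi_N(z_0,\eps_0)-\Phi(z_0,\eps_0)|)\big]\le CN^3\eps_0^{-K}.$$
\end{proposition}

\begin{proof}
Let $n=kN$, and define $\Phi_n$ from an independent Brownian motion of size $n$ and the matrix $B\otimes I_k$. We denote its attached quantities by $p',q',w',v'$. As $k\to\infty$, the convergence in $*$-distribution~\cite{Cebron,Kemp,BCC} implies that $\Phi_n(z_0,\eps_0)\to\Phi(z_0,\eps_0)$ in probability. By Fatou's lemma, it suffices to prove the bound for $D=\Phi_N-\Phi_n$, uniformly in $k$.

\subsubsection*{Step 1}
The drift in Lemma~\ref{hj} is a quadratic polynomial in $(p,q,\bar q)$. Hence $D$, which vanishes at time $0$, solves the linear equation
$$dD=\big(V\eps\partial_\eps D+\Re(U\partial_zD)\big)dt+dM'',$$
where $V=(v+v')/2$, $U=-\eps(p+p')-\zeta(1-q-q')$, and $d\langle M''\rangle\le8V\,dt/N^2$. By~\eqref{dom}, we have $|U|+|\partial_zU|+\eps|\partial_\eps V|\le CV$.

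\subsubsection*{Step 2}
Let $K_0\ge1$, $\chi(z,\eps)=e^{-|\Re(z-z_0)|}\eps^{K_0}(1+\eps)^{-K_0-1}$ and $\eps_1>0$. For either sign, set
$$\mathcal L_t=\int_{\eps_1}^\infty\int_{\C/2\pi i\mathbb Z}e^{\pm ND}\chi\;d^2z\,\frac{d\eps}\eps.$$
Stop when one of the two Brownian motions, or its inverse, reaches a large norm. Before this time, and for $\eps\ge\eps_1$, the matrix $Y^*Y+\eps$ lies between two constant multiples of $|e^{-z}|^2B^*B+\eps$. Therefore $D$, $U$ and $V$ are bounded, and we may apply It\^o's formula under the integral.

We then integrate by parts in $z$ and in $\log\eps$. The boundary term at $\eps_1$ is negative because $V>0$. By Step 1, for a universal constant $C_0$, the drift of $\mathcal L_t$ is at most
$$\int_{\eps_1}^\infty\int e^{\pm ND}\chi\,V\Big(C_0-\frac{K_0-\eps}{1+\eps}\Big)d^2z\,\frac{d\eps}\eps.$$
Choose $K_0=2C_0+1$. The integrand is nonpositive for $\eps\le1$, and $V\le6$ for $\eps\ge1$. Thus $e^{-6(C_0+1)t}\mathcal L_t$ is a nonnegative local supermartingale. Letting $\eps_1\to0$, we obtain
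$$\E\int_0^\infty\int e^{N|D|}\chi\,d^2z\,\frac{d\eps}\eps\le C.$$

\subsubsection*{Step 3}
We have $|\eps\partial_\eps D|\le1$ and $|\partial_zD|\le2\sqrt{2+2/\eps}$. So $ND$ varies by $O(1)$ on the set where $|z-z_0|\le\sqrt{\eps_0}/N$ and $|\log(\eps/\eps_0)|\le1/N$. This set has measure of order $\eps_0/N^3$, and $\chi\ge c\eps_0^{K_0}$ on it. The result follows with $K=K_0+1$.
\end{proof}

\subsection{The smallest singular value}
As in~\cite{BCKP}, we approximate the last increment of the process by an affine one. A crude approximation is enough here.

\begin{lemma}\label{smin}
Let $t\in[N^{-T},T]$. For all $z$ and all $\delta>0$, the smallest singular value of $Y$ satisfies $\mathbb P(s_{\min}(Y)<\delta)\le N^C\delta^{1/3}$.
\end{lemma}

\begin{proof}
Let $r\le N^{-T}$, $G'=G_tG_{t-r}^{-1}$ and $W'=W_t-W_{t-r}$. The equation of the inverse process gives $G'^{-1}=1-W'+E$ with $\E\Tr(E^*E)\le CNr^2$. Moreover,
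$$Y=G'\big(e^{-z}G_{t-r}B-1+W'-E\big).$$
Up to a phase, $W'$ is the sum of a GUE matrix $H$, with entries of variance at least $r/2N$, and of an independent matrix. Condition on the latter and on $G_{t-r}$, and let $M$ be any deterministic matrix. For a unit vector $e$, the Schur complement formula gives $e^*(M+H)^{-1}e=(e^*He+c)^{-1}$, with $c$ independent of $e^*He$ (compare~\cite{APSSS}). This quantity exceeds $L$ in modulus with probability at most $C\sqrt{N/r}/L$. By polarization and a union bound,
$$\mathbb P\big(\|(M+H)^{-1}\|>r^{-3/4}\big)\le CN^4r^{1/4}.$$
Markov's inequality gives $\mathbb P(\|E\|>r^{3/4}/2)\le CNr^{1/2}$ and $\mathbb P(\|G'^{-1}\|>2)\le CNr$. Hence $\mathbb P(s_{\min}(Y)<r^{3/4}/4)\le CN^4r^{1/4}$. This proves the lemma for $\delta\le N^{-3T/4}/4$, and it is trivial for larger $\delta$ if $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Fix $\lambda=e^z$ and omit $z$ from the notation. Both $\Phi_N$ and $\Phi$ increase with $\eps$, and $2h_N(\lambda)=N(\Phi_N(0)-\Phi(0))$. If $s_{\min}(Y)^2\ge N\eps$, then $N(\Phi_N(\eps)-\Phi_N(0))\le1$. Therefore
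\begin{equation}\label{reg}
\mathbb P\big(N(\Phi_N(\eps)-\Phi_N(0))>1\big)\le N^C\eps^{1/6}.
\end{equation}
Choose $C_1$ such that the right-hand side is at most $1/4$ for $\eps=N^{-C_1}$. Set $n_k=2^kN$ and $\eps_k=n_k^{-C_1}$. We apply~\eqref{reg} and Proposition~\ref{comp} in size $n_k$ to $B\otimes I_{2^k}$, which leaves $\Phi$ unchanged. With positive probability, $\Phi_{n_k}(\eps_k)-\Phi_{n_k}(\eps_{k+1})\le1/n_k$ and $|\Phi_{n_k}-\Phi|\le C\log n_k/n_k$ at both $\eps_k$ and $\eps_{k+1}$. Hence $\Phi(\eps_k)-\Phi(\eps_{k+1})\le C\log n_k/n_k$. Summing over $k$, we get
$$0\le N(\Phi(\eps)-\Phi(0))\le C\log N\qquad\text{for all }\eps\le N^{-C_1}.$$
Now let $a\ge0$ and $\eps=N^{-C_1}e^{-a/2K}$. By~\eqref{reg} and Proposition~\ref{comp},
$$\mathbb P\big(2|h_N(\lambda)|>C\log N+a\big)\le N^C\eps^{1/6}+CN^3\eps^{-K}e^{-a}\le N^{C'}e^{-a/12K},$$
which gives the first item. The difference in the second item is $\frac1{2\pi}\int h_N\,\Delta f$. We conclude with Jensen's inequality for the probability measure $|\Delta f|/\|\Delta f\|_{L^1}$, followed by Markov's inequality.
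\end{proof}

\section{The joint law of the eigenvalues}\label{sec:joint}

In this section, we prove Theorem~\ref{joint} by comparing the Iwasawa and Schur decompositions of $G_t$. In the rest of the paper, $B=I_N$, and constants may depend on $t$ and $\zeta$. We write $z=x+i\theta$ and $\ell_j=(N+1)/2-j$, so that $\mathcal V(z)=|\det(e^{\ell_jz_k})|^2$.

\subsection{Horizontal Brownian motion}
Let $\tilde W$ have the law of $W$, let $\tilde W^-$ be its strictly lower triangular part, and set $S=\tilde W^--(\tilde W^-)^*$. Define $K$ by the Stratonovich equation $dK=K\circ dS$, with $K_0=I_N$. The law of $K$ does not depend on $\zeta$. The off-diagonal skew-Hermitian matrices generate $\mathfrak{su}(N)$, so by H\"ormander's theorem $K_t$ has a smooth density $\Theta_t$ on $SU(N)$. We denote by $\Theta(du)$ the measure on $[0,2\pi)^N$ with density $\Theta_t(e^{iu})$ with respect to the Haar measure of the diagonal torus of $SU(N)$.

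\begin{lemma}\label{iwa}
One can realize $G_t$ as $K_tR_t$, where $R_t$ is upper triangular with diagonal $\exp(\xi+\omega\ell/N)$, and $\xi$ is independent of $K_t$.
\end{lemma}

\begin{proof}
The It\^o integral $W=\int K\,d\tilde W\,K^*$ is a Brownian motion with the right covariance. Let $G$ be the process it drives, so that $dG=\circ\,dW\,G$, and set $R=K^*G$. Then
$$\circ\,dR\,R^{-1}=d\tilde W-dS+\tfrac12(d\tilde W\,dS-dS\,d\tilde W).$$
The last two products are diagonal, with $j$-th entries $(\zeta(N-j)-(j-1))dt/N$ and $(\zeta(j-1)-(N-j))dt/N$. The right-hand side is therefore upper triangular, with diagonal $d\tilde W_{jj}+(1+\zeta)\ell_j\,dt/N$. The vector $\xi=(\tilde W_{jj}(t))_j$ is independent of $S$.
\end{proof}

\subsection{Proof of Theorem~\ref{joint}}
\subsubsection*{Step 1}
Assume that $|\zeta|<1$. Then $G_t$ has a smooth density $p_t$ with respect to the Haar measure, which is invariant under unitary conjugation. Set $F_t(g)=\int p_t(gn)\,dn$, the integral being over unipotent upper triangular matrices. In the Iwasawa coordinates $g=ke^xn$, the Haar measure is $e^{4\langle\ell,x\rangle}dk\,dx\,dn$. So the coordinates $(k,x)$ of $G_t$ have density $e^{4\langle\ell,x\rangle}F_t(ke^x)$.

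By Lemma~\ref{iwa}, they also have a continuous density $\pi_t(k,x)$ with Gaussian decay in $x$. For diagonal $k$, the function $\pi_t(e^{i\theta},x)$ is proportional to the density at $z\in(\C/2\pi i\mathbb Z)^N$ of $iu+\xi+\omega\ell/N$, where $u$ is distributed according to $\Theta$ independently of $\xi$.

These two densities agree everywhere. Indeed, $F_{t/2}$ agrees almost everywhere with a bounded continuous function. By Tonelli's theorem, $F_t(g)=\E[F_{t/2}(G_{t/2}^{-1}g)]$ for every $g$. Since $G_{t/2}$ has a density, $F_t$ is continuous.

\subsubsection*{Step 2}
For the Lebesgue measure, the Schur decomposition has Jacobian $\prod_{j<k}|\lambda_j-\lambda_k|^2$ (see~\cite[Chapter 6]{HKPV}). In our coordinates, this says that the spectrum of $G_t$ is distributed as $\{e^{z_j}\}$, where $z$ has density proportional to
$$\mathcal V(z)\,e^{2\langle\ell,x\rangle}F_t(e^z)=\mathcal V(z)\,e^{-2\langle\ell,x\rangle}\pi_t(e^{i\theta},x).$$
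Weighting the law of $\xi_j$ by $e^{-2\ell_j\Re\xi_j}$ translates it by $-\ell_j\E[\xi_j(\xi_j+\bar\xi_j)]=-\omega\ell_j/N$, which cancels the drift. Thus the law of $z$ is proportional to $\int Z^\zeta(u)P_u^\zeta\,\Theta(du)$, where $Z^\zeta(u)=\E[\mathcal V(iu+\xi)]$.

\subsubsection*{Step 3}
For $a\in\mathbb R$, define the positive definite matrix $T^\zeta(a)$ by
$$T^\zeta(a)_{jk}=\E\big[e^{\ell_j(ia+\xi_1)}\overline{e^{\ell_k(ia+\xi_1)}}\big]=e^{i(\ell_j-\ell_k)a}\exp\Big(\frac t{2N}\big(\zeta\ell_j^2+\bar\zeta\ell_k^2+2\ell_j\ell_k\big)\Big).$$
With $D_\zeta=\operatorname{diag}(e^{t\zeta\ell_j^2/2N})$, we have
\begin{equation}\label{gram}
T^\zeta(a)=D_\zeta T^0(a)D_\zeta^*.
\end{equation}
Expanding the two determinants in $\mathcal V$, we deduce that $Z^\zeta(u)=|\det D_\zeta|^2Z^0(u)$. The theorem follows for $|\zeta|<1$, with
\begin{equation}\label{Pi}
\Pi(du)\propto Z^0(u)\,\Theta(du).
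\end{equation}
It extends to $|\zeta|=1$, because $P_u^\zeta$ and the law of $G_t$ are weakly continuous in $\zeta$.\qed

\section{Determinantal approximation}\label{sec:det}

Here $u\in[0,2\pi)^N$ is fixed, and all estimates are uniform in $u$. We show that $P_u^\zeta$ is within relative entropy $O(N^{2/3}\log N)$ of a determinantal process, when $|\zeta|<1$ or $\zeta=-1$.

If $|\zeta|<1$, we use the coordinates $x$ and $y=\theta-(\omega_2/\omega_1)x$. The two coordinates of $\xi_j$ are then independent, with variances $\omega_1/2N$ and $s/N$, where
$$s=t-|\omega|^2/2\omega_1\in(0,t).$$
If $\zeta=-1$, then $x=0$, and we set $y=\theta$ and $s=t$.

\subsection{Definition}
Order the indices according to $u_j$. Split them into $M\le CN^{2/3}$ consecutive groups, such that each group has at most $N^{1/3}$ elements and its values $u_j$ differ by at most $N^{-2/3}$. Let $n_a$ be the size of the group $a$, and $\bar u_a$ the mean of its values. Under $P_u^\zeta$, we mark each point $z_j$ with its group.

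Set $T_a=T^0(\bar u_a)$. The function $b\mapsto\log\det(\sum_ae^{b_a}T_a)-\sum_an_ab_a$ is invariant under the addition of a constant, and coercive on $\{\max_ab_a=0\}$. Its minimum provides weights $\beta_a>0$ such that
\begin{equation}\label{scal}
\Tr(\beta_aT_a\mathsf T^{-1})=n_a\quad\text{for all }a,\qquad\text{where }\mathsf T=\sum_a\beta_aT_a.
\end{equation}
These weights do not depend on $\zeta$.

Take $N$ independent marked points $(z_j,a_j)$, where $a_j$ has law proportional to $(\beta_a)_a$ and $z_j=i\bar u_{a_j}+\xi_j$. We define $Q_u^\zeta$ as their law weighted by $\mathcal V(z)$ and normalized. Both $P_u^\zeta$ and $Q_u^\zeta$ are now regarded as laws of unordered marked configurations. Under $Q_u^\zeta$, the points $e^{z_j}$ form a determinantal projection process.

\subsection{Relative entropy}
We use the following theorem.

\begin{theo*}[Gurvits~\cite{Gurvits}]
If $A_1,\ldots,A_N$ are positive semidefinite $N\times N$ matrices with $\Tr A_j=1$ and $\sum_jA_j=I_N$, then the coefficient of $x_1\cdots x_N$ in $\det(\sum_jx_jA_j)$ is at least $N!/N^N$.
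\end{theo*}

\begin{proposition}\label{ent}
We have $H(P_u^\zeta\,|\,Q_u^\zeta)\le CN^{2/3}\log N$.
\end{proposition}

\begin{proof}
We omit $\zeta$. Let $u'$ be obtained from $u$ by replacing each coordinate by the mean of its group.

\subsubsection*{Step 1}
On $\C^N$, the law $P_u$ has density proportional to $\exp(\frac Ns\sum_ju_jy_j)$ with respect to a symmetric measure which does not depend on $u$. Let $e_j$ be the mean of $y_j$ under $P_u$. Exchanging two coordinates shows that $e_j\le e_k$ whenever $u_j\le u_k$.

The function $\mathcal V$ is $2\pi$-periodic in each $y_j$. Given $x$, and $y$ modulo $2\pi$, the variable $y_j-u_j$ is therefore a discrete Gaussian on a coset of $2\pi\mathbb Z$. Hence
\begin{equation}\label{first}
\E_{P_u}|y_j-u_j|\le C,
\end{equation}
and the oscillations of $(e_j)$ over the groups have a bounded sum. Under $P_{u'}$, the mean of $y_j$ is constant on each group, and $u_j-u'_j$ sums to zero on each group. Thus
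$$H(P_u|P_{u'})+H(P_{u'}|P_u)=\frac Ns\sum_j(u_j-u_j')e_j\le CN\cdot N^{1/3}N^{-2/3}=CN^{2/3}.$$

\subsubsection*{Step 2}
As a law of marked configurations, $P_{u'}$ is $Q_u$ conditioned on the event $\mathcal C$ that each mark $a$ appears exactly $n_a$ times. By Andr\'eief's identity and~\eqref{gram}, the generating function of these numbers of appearances is $\det(\sum_ax_a\beta_aT_a)/\det\mathsf T$.

By~\eqref{scal}, Gurvits' theorem applies to the matrices $\mathsf T^{-1/2}\beta_aT_a\mathsf T^{-1/2}/n_a$, each repeated $n_a$ times. It gives
$$Q_u(\mathcal C)\ge\frac{N!}{N^N}\prod_a\frac{n_a^{n_a}}{n_a!}\ge\prod_a\frac1{e\sqrt{n_a}}\ge e^{-CN^{2/3}\log N}.$$
We conclude with $H(P_u|Q_u)\le H(P_u|P_{u'})-\log Q_u(\mathcal C)$.
\end{proof}

\subsection{Concentration}
By the entropy inequality, every event $E$ satisfies
\begin{equation}\label{transfer}
P_u^\zeta(E)\le\frac{CN^{2/3}\log N}{\log(1/Q_u^\zeta(E))}.
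\end{equation}
Pemantle and Peres~\cite[Section 3]{PP} proved the following. If a function $\mathcal F$ changes by at most $1$ when a point is added, then under a determinantal process with $N$ points it deviates from its mean by $a$ with probability at most $5\exp(-a^2/(16(a+2N)))$. Together with~\eqref{transfer}, this gives the next statement.

\begin{corollary}\label{conc}
Let $|\zeta|<1$ and $k\ge1$. If a function $\mathcal F$ of the configuration $\{e^{z_j}\}$ changes by at most $(\log N)^k$ when a point is added, then for $N$ large
$$P_u^\zeta\big(|\mathcal F-\E_{Q_u^\zeta}\mathcal F|\ge N^{19/20}\big)\le N^{-1/5}.$$
\end{corollary}

\section{The unitary Brownian motion}\label{sec:unit}

In this section $\zeta=-1$, so that $z_j=i\theta_j$, and we now write $\xi_j=\theta_j-u_j$. We show that the displacements $\xi_j$ are locally equal to $t\psi(\theta_j)$ on average, up to $o(N^{-1/2})$. We then translate this into a property of the weights $\beta_a$. Expectations refer to the joint law of $(u,\theta)$ in Theorem~\ref{joint}. We fix a compact interval $J'\subset I_t$ of length less than $2\pi$.

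\subsection{Generalities}
For $\alpha=\phi+i\eta$ with $0<\eta\le1$, set $c(\theta)=\cot\frac{\alpha-\theta}2$, $c_j=c(\theta_j)$ and $c_j'=c'(\theta_j)$. Set also
$$m_N(\alpha)=\frac1N\sum_jc_j,\qquad m_t(\alpha)=\int c\,\nu_t\,d\theta,\qquad\Lambda=N(m_N-m_t).$$
By Biane's results~\cite{Biane}, we have $\partial_tm_t=-\frac12m_tm_t'$, and $m_t$ continues analytically across $I_t$, with boundary value $\psi-2\pi i\nu_t$.

The function $\alpha\mapsto h_N(e^{i\alpha})$ is harmonic for $\eta>0$, and $\Lambda=4\partial_\alpha[h_N(e^{i\alpha})]$. Theorem~\ref{local} and the interior estimates for harmonic functions give, uniformly for times in $[t/2,t]$ and for every $q<\infty$,
\begin{equation}\label{rig}
\|\Lambda\|_{L^q}+\eta\|\Lambda'\|_{L^q}\le C_q\,\eta^{-1}\log N.
\end{equation}

The identity $1+\cot A\cot B=(\cot A-\cot B)\cot(B-A)$ has two consequences. First,
\begin{equation}\label{cot}
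\sum_jc_j'+\sum_{j\ne k}c_j\cot\frac{\theta_j-\theta_k}2=\frac{N^2}2(1+m_N^2).
\end{equation}
Second, let $\mathsf m$ be a real measure on the circle and $g(\alpha)=\int c\,d\mathsf m$. Apply the identity with two parameters $\alpha,\alpha'$, differentiate, and set $\alpha'=\bar\alpha$. We get $\int(1+|c|^2)d\mathsf m=-2\coth\eta\,\Im g$, and
\begin{equation}\label{two}
\begin{aligned}
\int c\,\overline{c'}\,d\mathsf m&=-i\,\eta^{-2}\Im g+O(|g|+\eta^{-1}|g'|),\\
\int|c'|^2d\mathsf m&=-\eta^{-3}\Im g+O(|g|+\eta^{-2}|g'|).
\end{aligned}
\end{equation}

From now on, $\phi\in J'$, $\eta=N^{-3/5}$ and $\mathcal E=N^{4/5}(\log N)^3$. We write $m=m_t(\alpha)$ and $\varsigma=-\Im m$. The number $\varsigma$ is bounded below, and $m$ and $m_t'(\alpha)$ are bounded.

\subsection{Mesoscopic fluctuations}
The next lemma follows the method of characteristics of~\cite{HL,AL}.

\begin{lemma}\label{var}
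We have $\E|\Lambda|^2=\eta^{-2}+O(\mathcal E)$.
\end{lemma}

\begin{proof}
At time $r$, the arguments of the eigenvalues satisfy Dyson's equation
$$d\theta_j=N^{-1/2}dB_j+\frac1{2N}\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,dr,$$
with independent real Brownian motions $B_j$. Differentiating~\eqref{cot} in $\alpha$, we find $dm_N=-\frac12m_Nm_N'\,dr+N^{-3/2}\sum_jc_j'\,dB_j$.

Set $\alpha_r=\alpha-(t-r)m/2$, with imaginary part $\eta_r=\eta+(t-r)\varsigma/2$. Then $m_r(\alpha_r)=m$, and $m_r'(\alpha_r)=m_t'(\alpha)/(1-(t-r)m_t'(\alpha)/2)$. The latter is bounded for $r\in[t-r_0,t]$ if $r_0$ is a small constant. Along this path,
$$d\Lambda=-\tfrac12\Lambda\,m_N'\,dr+N^{-1/2}\sum_jc_j'\,dB_j .$$
By~\eqref{rig} and~\eqref{two},
$$\frac d{dr}\E|\Lambda|^2=\varsigma\,\eta_r^{-3}+O\big((\log N)^3(\eta_r^{-2}+N^{-1}\eta_r^{-4})\big).$$
We integrate from $t-r_0$ to $t$. The initial value is $O((\log N)^2)$ by~\eqref{rig}.
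\end{proof}

We combine this with integration by parts, that is, with loop equations as in~\cite{Johansson}.

\begin{lemma}\label{loop}
We have $\E\big|\sum_j(\Im c_j)(\xi_j-t\Re m)\big|^2=O(\mathcal E)$.
\end{lemma}

\begin{proof}
Set $L=\frac1t\sum_jc_j\xi_j$, $X=NL-\frac{N^2}2(1+m_N^2)$ and $\mathsf D=\sum_jc_j\partial_{\theta_j}$. Given $u$, the density of $\theta$ is proportional to $\mathcal V(i\theta)\exp(-N\sum_j\xi_j^2/2t)$. Integration by parts and~\eqref{cot} give $\E[XF]=\E[\mathsf DF]$ for smooth $F$ of moderate growth. Substituting $m_N=m+\Lambda/N$, we obtain
$$\frac1t\sum_j(\Im c_j)(\xi_j-t\Re m)=\Im\big(L-N(\Re m)m_N\big)=\Im\Big(\frac XN-i\varsigma\Lambda+\frac{\Lambda^2}{2N}\Big).$$
The last term is negligible by~\eqref{rig}, so it remains to estimate $\E|X/N-i\varsigma\Lambda|^2$.

Let $\Gamma=\frac1N\sum_jc_j\overline{c_j'}$. By~\eqref{rig} and~\eqref{two}, $\Gamma=i\varsigma\eta^{-2}+O(\mathcal E)$ in $L^2$. Taking $F=\bar\Lambda$ gives $\E[X\bar\Lambda]=N\E\Gamma$, and taking $F=\bar X$ gives
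$$\frac{\E|X|^2}{N^2}=\frac1{tN}\E\sum_j|c_j|^2+\frac1{tN}\E\sum_jc_j\overline{c_j'}\,\xi_j-\E[\overline{m_N}\,\Gamma].$$
The first term is $O(1/\eta)$. For the second, we apply~\eqref{two} to the measure $\frac1{tN}\E\sum_j\xi_j\delta_{\theta_j}$. Since $\E X=0$ for every $\alpha$, its transform is $g=\frac12(1+\E[m_N^2])$, and the second term equals $i\varsigma\eta^{-2}\Re m+O(\mathcal E)$. The third term is $-(\Re m+i\varsigma)\,i\varsigma\eta^{-2}+O(\mathcal E)$. Hence $\E|X|^2/N^2=\varsigma^2\eta^{-2}+O(\mathcal E)$. With Lemma~\ref{var},
$$\E\Big|\frac XN-i\varsigma\Lambda\Big|^2=\frac{\E|X|^2}{N^2}+2\Re(i\varsigma\,\E\Gamma)+\varsigma^2\E|\Lambda|^2=(1-2+1)\frac{\varsigma^2}{\eta^2}+O(\mathcal E).\qedhere$$
\end{proof}

We now pass to compactly supported test functions. Let $J$ be a compact interval in the interior of $J'$.

\begin{lemma}\label{test}
With probability tending to $1$, the following holds for all $A>0$ and all smooth functions $f$ on the circle which are supported in $J$ and satisfy $\|f^{(k)}\|_\infty\le AN^{k/2}$ for $0\le k\le12$:
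$$\Big|\sum_jf(\theta_j)(\xi_j-t\psi(\theta_j))\Big|\le AN^{9/20},\qquad\Big|\sum_jf(\theta_j)-N\int f\nu_t\Big|\le AN^{7/10}.$$
\end{lemma}

\begin{proof}
Let $\mathsf P$ be the convolution with the Poisson kernel $-\frac1{2\pi}\Im c$. Its Fourier multiplier is $e^{-\eta|n|}$. Write $f=\mathsf P\tilde f+(1-\mathsf P)^{11}f$, where $\tilde f=\sum_{k\le10}(1-\mathsf P)^kf$. We have $|\tilde f|\le CA$ everywhere, $|\tilde f|\le CA\eta$ outside $J'$, and
$$\|(1-\mathsf P)^{11}f\|_\infty\le C\eta^{11}\|f^{(12)}\|_{L^2}\le CA\eta.$$
So every real measure $\mathsf m$, of total variation $\|\mathsf m\|$, satisfies
$$\Big|\int f\,d\mathsf m\Big|\le CA\big(\|\mathsf P\mathsf m\|_{L^1(J')}+\eta\|\mathsf m\|\big).$$

Take first $\mathsf m=\sum_j(\xi_j-t\tilde\psi(\theta_j))\delta_{\theta_j}$, where $\tilde\psi$ is smooth, periodic, and equal to $\psi$ near $J'$. By~\eqref{first}, $\E\|\mathsf m\|\le CN$. For $\phi\in J'$, we have $|\tilde\psi(\theta_j)-\Re m|\le C(\eta+\operatorname{dist}(\theta_j,\phi))$. Lemma~\ref{loop} then gives $\E\|\mathsf P\mathsf m\|_{L^1(J')}\le C\mathcal E^{1/2}+CN\eta\log N=o(N^{9/20})$.

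For $\mathsf m=\sum_j\delta_{\theta_j}-N\nu_t$, the bound~\eqref{rig} gives $\E\|\mathsf P\mathsf m\|_{L^1(J')}\le CN^{3/5}\log N$. Both claims follow from Markov's inequality.
\end{proof}

\subsection{Regularity of the weights}
Define the periodic measure $\beta=\sum_a\sum_{k\in\mathbb Z}\beta_a\delta_{\bar u_a+2\pi k}$ on $\mathbb R$, which depends on $u$. For $\theta\in\mathbb R$, let
$$\kappa_\theta(d\hat u)\propto e^{-N(\theta-\hat u)^2/2t}\beta(d\hat u)$$
be the associated probability measure, and let $b(\theta)$ be its mean. Weighting $\kappa_\theta$ by $e^{r\sqrt N\hat u}$ gives $\kappa_{\theta+rt/\sqrt N}$. In particular, $b$ is nondecreasing. Set $b_0(\theta)=\theta-t\psi(\theta)$.

\begin{proposition}\label{smooth}
For every compact set $J_0\subset I_t$ and every $\eps>0$,
$$\Pi\Big(\operatorname{Leb}\{\theta\in J_0:\sqrt N|b(\theta)-b_0(\theta)|\ge\eps\}\ge2\eps\Big)\longrightarrow0.$$
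\end{proposition}

\begin{proof}
By a finite covering, we may assume that $J_0$ lies in the interior of $J$. With $\Pi$-probability tending to $1$, the vector $u$ is such that the event of Lemma~\ref{test} has $P_u^{-1}$-probability at least $1/2$. Fix such a vector, and suppose that $\sqrt N(b-b_0)\ge\eps$ on a subset of $J_0$ of measure at least $\eps$. We show that this is impossible for $N$ large; the opposite sign is symmetric.

Let $C_1\ge1$ be a Lipschitz constant of $b_0$ on $J$, and $l=\eps/(2C_1\sqrt N)$. There are at least $\eps/2l$ disjoint intervals $[\phi,\phi+l)$ whose left endpoints belong to this subset. Since $b$ is nondecreasing,
\begin{equation}\label{gap}
\sqrt N(b(\theta')-b_0(\theta))\ge\eps/2\quad\text{whenever $\theta$ and $\theta'$ lie in the same interval.}
\end{equation}
Let $0\le f\le1$ be a sum of translates of one smooth bump, placed in the right halves of these intervals. It satisfies the hypotheses of Lemma~\ref{test} with $A$ independent of $N$, and $\int f\nu_t\ge2c_1$ for a constant $c_1>0$.

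Reduce each $\theta_j$ modulo $2\pi$ into a fixed period containing $J$. Let $\hat u_j$ be $\bar u_{a_j}$ shifted by the same multiple of $2\pi$, and set
$$S=\sqrt N\sum_jf(\theta_j)(\hat u_j-b_0(\theta_j)),\qquad E=\Big\{S\le N^{24/25},\ \sum_jf(\theta_j)\ge c_1N\Big\}.$$
Under $P_u^{-1}$, the variable $\hat u_j-b_0(\theta_j)$ differs from $t\psi(\theta_j)-\xi_j$ by at most $N^{-2/3}$. Therefore $P_u^{-1}(E)\ge1/2$ for $N$ large.

Under $Q_u^{-1}$, given the reduced angles, the variables $\hat u_j$ are independent with laws $\kappa_{\theta_j}$. Take $r=\eps/(4C_1t)$, so that $rt/\sqrt N=l/2$. By~\eqref{gap},
$$\log\E_{Q_u^{-1}}[e^{-rS}\,|\,\theta]=-\sum_j\int_0^{rf(\theta_j)}\sqrt N\Big(b\Big(\theta_j-\frac{r't}{\sqrt N}\Big)-b_0(\theta_j)\Big)dr'\le-\frac{r\eps}2\sum_jf(\theta_j).$$
Hence $Q_u^{-1}(E)\le e^{-cN}$, which contradicts~\eqref{transfer}.
\end{proof}

\section{Bulk universality}\label{sec:univ}

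We come back to $|\zeta|<1$ and prove Theorem~\ref{univ}. We write $Q=Q_u^\zeta$. The measure $\beta$ is the one studied in Section~\ref{sec:unit}, since neither $\Pi$ nor the weights $\beta_a$ depend on $\zeta$.

\subsection{The determinantal process}
Under $Q$, the points $z_j\in\C/2\pi i\mathbb Z$ have density proportional to $\mathcal V(z)\prod_j\mathcal W(z_j)$, where
$$\mathcal W(z)=e^{-Nx^2/\omega_1}\int e^{-N(y-\hat u)^2/2s}\beta(d\hat u).$$
Their kernel is that of the projection onto the span $\mathcal H$ of the functions $e^{\ell_jz}$ in $L^2(\mathcal W)$. Their intensity is
\begin{equation}\label{ext}
\rho(z)=\sup_{f\in\mathcal H\setminus\{0\}}\frac{|f(z)|^2\mathcal W(z)}{\int|f|^2\mathcal W}.
\end{equation}

A Laplace transform is log-convex, so $\log\mathcal W(z)+CN|z-z_1|^2$ is convex for every $z_1$. Thus $|f|^2\mathcal W\,e^{CN|z-z_1|^2}$ is subharmonic. The mean value inequality on a disc of radius $N^{-1/2}$ gives, for every $u$,
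\begin{equation}\label{bound}
\rho\le CN.
\end{equation}
By Hadamard's inequality, the $k$-point correlation function is at most $(CN)^k$.

Let $\Omega$ be the preimage of $\Sigma_t$ in the cylinder. The point of $\Omega$ with parameters $(\phi,v)$ in~\eqref{param} has coordinates $x=-\omega_1v+\omega_2\psi(\phi)/2$ and $y=\phi-(t-s)\psi(\phi)$. The density of $\mu_t$ in the variable $z$ is therefore
\begin{equation}\label{dens}
\sigma_0(z)=|e^z|^2\sigma(e^z)=\frac1{2\pi\omega_1\,(1-(t-s)\psi'(\phi))}.
\end{equation}

\subsection{Proof of Theorem~\ref{univ}}
\subsubsection*{Step 1}
We first reduce the problem to $Q$. Let $F_N$ be equal to $F$ when the disc on which $F$ depends contains at most $(\log N)^2$ points, and to $0$ otherwise. Let $\mathcal F_N$ be the left-hand side in Theorem~\ref{univ}, with $F_N$ in place of $F$. By Theorem~\ref{local}, applied to a bump at scale $N^{-1/2}$, the truncation acts with probability at most $N^Ce^{-c(\log N)^2}$, uniformly in $\lambda\in O$. Its effect thus tends to $0$ in $L^1$.

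Both $|\mathcal F_N|$ and the change of $N\mathcal F_N$ under the addition of a point are bounded by a power of $\log N$. Theorem~\ref{joint} and Corollary~\ref{conc} give $\E|\mathcal F_N-\E_Q\mathcal F_N|\to0$. By~\eqref{bound}, $\E_Q\mathcal F_N$ is bounded. So it suffices to prove that $\E_Q\mathcal F_N$ converges to the announced limit in $\Pi$-probability.

In the same way, Theorem~\ref{local} and Corollary~\ref{conc} show that $\int f\rho/N\to\int f\sigma_0$ in $\Pi$-probability, for every $f\in C_c^\infty(\Omega)$. By Proposition~\ref{smooth} and a diagonal argument, we can find sets of $\Pi$-probability tending to $1$ such that, along any sequence of vectors $u$ chosen in these sets:
\begin{enumerate}
\item $\sqrt N(b-b_0)\to0$ in measure on the compact subsets of $I_t$;
\item $\rho/N\to\sigma_0$ vaguely on $\Omega$.
\end{enumerate}
We fix such a sequence. Since the limit is prescribed, we are free to extract subsequences.

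\subsubsection*{Step 2}
We compute the local form of the weight. By (1) and Fubini's theorem, along a subsequence and for almost every $\phi\in I_t$, the function
$$r\mapsto\sqrt N\big(b(\phi+rt/\sqrt N)-b_0(\phi)\big)$$
converges locally in measure to $rt\,b_0'(\phi)$. It is monotone, so the convergence is locally uniform. This function is the derivative of the log-Laplace transform of $\mathsf u=\sqrt N(\hat u-b_0(\phi))$ under $\kappa_\phi$. Hence $\mathsf u$ converges in law to a centered Gaussian variable of variance $t(1-t\psi'(\phi))$, which may be zero.

Let $z_0\in\Omega$ have such a parameter $\phi$, and let $y_0$ be its second coordinate. We have $y_0-b_0(\phi)=s\psi(\phi)$ and $\phi-b_0(\phi)=t\psi(\phi)$. Expanding the squares, we get, for a constant $C_N$,
$$\int e^{-N(y_0+\mathsf y/\sqrt N-\hat u)^2/2s}\beta(d\hat u)=C_Ne^{-\sqrt N\psi(\phi)\mathsf y}\;\E_{\kappa_\phi}\exp\Big(\frac{\mathsf u^2}{2t}-\frac{(\mathsf y-\mathsf u)^2}{2s}\Big).$$
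Since $s<t$, the last integrand is bounded and equicontinuous in $\mathsf u$, locally uniformly in $\mathsf y$. The expectation therefore converges locally uniformly to a Gaussian integral, which is a positive multiple of
$$\exp\Big(-\frac{\psi'(\phi)\,\mathsf y^2}{2(1-(t-s)\psi'(\phi))}\Big).$$
Up to $o(1)$, the function $\mathsf z\mapsto-\log\mathcal W(z_0+\mathsf z/\sqrt N)$ is thus a real polynomial of degree two. Using $|\omega|^2=2\omega_1(t-s)$ and~\eqref{dens}, we find that its Laplacian is
$$\frac2{\omega_1}+\frac{|\omega|^2}{\omega_1^2}\,\frac{\psi'(\phi)}{1-(t-s)\psi'(\phi)}=4\pi\sigma_0(z_0).$$
Consequently, for almost every $z_0\in\Omega$, there are holomorphic polynomials $q_N$ such that, locally uniformly in $\mathsf z$,
\begin{equation}\label{fock}
\mathcal W(z_0+\mathsf z/\sqrt N)=(1+o(1))\,|e^{q_N(\mathsf z)}|^2e^{-\pi\sigma_0(z_0)|\mathsf z|^2}.
\end{equation}

\subsubsection*{Step 3}
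We identify the intensity. Every entire function $g$ satisfies
$$\int_{|\mathsf z|\le R}|g|^2e^{-\pi\sigma_0|\mathsf z|^2}d^2\mathsf z\ge\sigma_0^{-1}\big(1-e^{-\pi\sigma_0R^2}\big)|g(0)|^2 .$$
With~\eqref{ext} and~\eqref{fock}, this gives $\limsup\rho(z_0)/N\le\sigma_0(z_0)$ almost everywhere on $\Omega$. By~\eqref{bound} and dominated convergence, the positive part of $\rho/N-\sigma_0$ tends to $0$ in $L^1_{\rm loc}(\Omega)$. By (2), so does the negative part.

Using Fubini's theorem and the continuity of $\sigma_0$, we extract a further subsequence such that, for almost every $z_0\in\Omega$,
\begin{equation}\label{one}
\rho(z_0+\mathsf z/\sqrt N)/N\longrightarrow\sigma_0(z_0)\quad\text{in }L^1_{\rm loc}(d^2\mathsf z).
\end{equation}

\subsubsection*{Step 4}
Fix $z_0$ satisfying~\eqref{fock} and~\eqref{one}, and let $(f_j)$ be an orthonormal basis of $\mathcal H$. Consider
$$k_N(\mathsf z,\mathsf w)=\frac1N\,e^{q_N(\mathsf z)+\overline{q_N(\mathsf w)}}\sum_jf_j\Big(z_0+\frac{\mathsf z}{\sqrt N}\Big)\overline{f_j\Big(z_0+\frac{\mathsf w}{\sqrt N}\Big)}.$$
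These functions are holomorphic in $(\mathsf z,\bar{\mathsf w})$. They are locally uniformly bounded, by~\eqref{bound}, \eqref{fock} and the Cauchy--Schwarz inequality. By~\eqref{one}, every limit point equals $\sigma_0e^{\pi\sigma_0|\mathsf z|^2}$ on the diagonal, and hence equals $\sigma_0e^{\pi\sigma_0\mathsf z\bar{\mathsf w}}$ everywhere. The correlation functions of $\{\sqrt N(z_j-z_0)\}$ therefore converge locally uniformly to those of $\mathrm{Gin}_{\sigma_0(z_0)}$.

Let $\lambda=e^{z_0}$. The change of variables $\mathsf z\mapsto\sqrt N(e^{z_0+\mathsf z/\sqrt N}-\lambda)$ converges to $\mathsf z\mapsto\lambda\mathsf z$ in $C^1_{\rm loc}$. So the correlation functions of $\{\sqrt N(\lambda_j-\lambda)\}$ converge locally uniformly to those of $\mathrm{Gin}_{\sigma(\lambda)}$. On a fixed disc, the $k$-th one is at most $C^k$. The Janossy densities on this disc then converge, with the same bound, and
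$$\E_Q\big[F_N(\{\sqrt N(\lambda_j-\lambda)\})\big]\longrightarrow\E\big[F(\mathrm{Gin}_{\sigma(\lambda)})\big]$$
for almost every $\lambda\in O$. The left-hand side is bounded uniformly in $\lambda\in O$. Integrating over $O$ completes the proof.\qed

\end{document}
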